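\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\En}{\mathcal{E}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title{Sharp low-temperature bounds for the XY and $O(n)$ models\\ on Sierpinski gaskets and carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove matching upper and lower bounds for the classical $O(n)$ model, for every $n\ge2$, on fractal graphs of dimension $D$ whose resistance grows with distance $d$ as $d^{\zeta}$, $\zeta>0$. These include the Sierpinski gasket and pyramid and the infinitely ramified Sierpinski carpet. The logarithm of the two-point function is determined up to constant factors at all distances and all low temperatures $T$. The correlation length is of order $T^{-1/\zeta}$ and the susceptibility is of order $T^{-1-D/\zeta}$, without logarithmic corrections. For the XY-model on a finite gasket we also obtain two-sided bounds on the helicity modulus as a function of both size and temperature.
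\end{abstract}

\section{Introduction}

Gefen and coworkers \cite{gasb,gam} used an analogy with resistor networks \cite{stinch} to argue that spins with a continuous symmetry cannot order on fractals of dimension below two. The analogy also suggests a length scale. If the resistance at distance $d$ grows as $d^\zeta$, spin waves destroy coherence at a distance of order $T^{-1/\zeta}$. Vallat, Korshunov and Beck \cite{vkb} showed in the harmonic approximation that vortices on the Sierpinski gasket have finite energy. Mitrovi\'c and Bose \cite{mb} simulated the full XY-model on gaskets of up to 3282 sites. They saw the helicity modulus decrease with size and inferred that there is no transition at positive temperature. Simulations on the Sierpinski pyramid \cite{pyr} and carpet \cite{carp} led to the same conclusion. The finite-size behavior of the classical model was recently raised again in connection with fractal superconductors \cite{cany}.

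The rigorous results on these lattices that we know of bound correlations from above. There is no spontaneous magnetization on recurrent graphs \cite{cassi,mw}. The closest work is that of Koma and Tasaki \cite{kt}, who combined the McBryan--Spencer bound \cite{ms} with Simon's inequality \cite{simon} to prove exponential decay at all temperatures for the XY-model on a class of lattices of dimension below two. This does not identify the correlation length, for which a matching lower bound is needed. On other graphs, low-temperature order has been obtained from random paths with exponential intersection tails \cite{gs}, and from convexity once vortices have been excluded \cite{nw,dm}. In particular, Disertori and Mihailescu \cite{dm} bound the XY two-point function on a finite graph from below in terms of the resistance. Their constants depend on the size of the largest hole, and a fractal has holes of every size.

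In this paper we consider unit vectors $\sigma_x\in\mathbb R^n$, $n\ge2$, with energy
\begin{equation}\label{ham}
H=-\sum_{\langle x,y\rangle}\sigma_x\cdot\sigma_y ,
\end{equation}
in units where the coupling and Boltzmann's constant equal one. The XY-model is the case $n=2$. We prove that for all $T\le1$ and all sites $x,y$,
\begin{equation}\label{main}
-\ln\langle\sigma_x\cdot\sigma_y\rangle\asymp
\Big(\frac{d(x,y)}{\xi}\Big)^{\zeta}+\frac{d(x,y)}{\xi},
\qquad \xi=T^{-1/\zeta},
\end{equation}
where $\asymp$ means that the ratio lies between two positive constants. We then deduce two-sided bounds on the helicity modulus and the susceptibility. The main step is a bound on the probability of vortices that holds on every finite graph, whatever the size of its holes.

Section~\ref{results} develops the method and proves the results, and Section~\ref{summary} collects the conclusions.

\section{The analytical procedure and the results}\label{results}

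\paragraph{The lattices.}
Let $\Gamma=(V,E)$ be a connected graph with graph distance $d$ and closed balls $B(x,r)$. Orient the bonds arbitrarily and put $\En(f)=\|\nabla f\|^2=\sum_e(\nabla_ef)^2$. The resistance is $R(x,y)=\sup_f|f(x)-f(y)|^2/\En(f)$, and it is a metric. We write $R_\Lambda$ and $\En_\Lambda$ for the same quantities on the subgraph induced by $\Lambda$. We assume that for some $C_0$, $D$ and $0<\zeta\le1$,
\begin{equation}\label{ass}
C_0^{-1}\le\frac{|B(x,r)|}{r^{D}}\le C_0\quad(1\le r\le\operatorname{diam}\Gamma),
\qquad
C_0^{-1}\le\frac{R(x,y)}{d(x,y)^{\zeta}}\le C_0\quad(x\ne y).
\end{equation}
The letters $c,C$ denote positive constants that depend only on $C_0,D,\zeta,n$. By the volume bound, degrees are bounded, and an $s$-separated subset of a ball of radius $r\ge s$ has at most $C(r/s)^D$ points. Hence any subset of that ball is covered by $C(r/s)^D$ balls of radius $s$ centered in the subset.

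These are standard conditions for strongly recurrent graphs \cite{bck}. They hold for the gasket and the pyramid of order $m$, uniformly in $m\le\infty$ \cite{kigami,bck}, and for the infinite planar carpet graph \cite{bb,bck}. The exponents are listed in Table~\ref{tab}.

Put $\beta=1/T\ge1$, $\xi=\beta^{1/\zeta}$ and $G(x,y)=\langle\sigma_x\cdot\sigma_y\rangle$. If $\Gamma$ is infinite, $\langle\cdot\rangle$ is any limit of free-boundary states on finite sets exhausting $V$. In that case we work in a finite set that contains all the balls used in the argument. The estimates do not depend on this set.

The free field on a finite connected graph with root $o$ is the Gaussian field $\eta$ with $\eta_o=0$ and density proportional to $e^{-\En(\eta)/2}$. The variance of $\eta_u-\eta_v$ is the resistance between $u$ and $v$. The following estimates are of a familiar kind \cite{bck,kz}.

\begin{lemma}\label{geo}
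There are a constant $\epsilon>0$ and an integer constant $K$ such that, for all sites $x,u,v$ and integers $r\ge1$:
\begin{itemize}
\item[(a)] some $f:V\to[0,1]$ with $\En(f)\le Cr^{-\zeta}$ equals $1$ on $B(x,\epsilon r)$ and $0$ at distance $\ge r$ from $x$;
\item[(b)] $R_\Lambda(u,v)\le Cd(u,v)^\zeta$ whenever $\Lambda\supset B(u,Kd(u,v))$;
\item[(c)] the free field on $B=B(x,r)$, rooted at $x$, satisfies $P(\max|\eta|\ge s)\le Ce^{-cs^2/r^\zeta}$ for $s>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\Sigma$ be the sphere of radius $r$ about $x$. If it is empty, take $f=1$. Otherwise, with $2C_0^2\epsilon^\zeta=1/9$, cover it by at most $C$ balls $B(w,\epsilon r)$, $w\in\Sigma$. Choose $h_w$ with $h_w(x)=1$, $h_w(w)=0$ and $\En(h_w)\le2C_0r^{-\zeta}$. By (\ref{ass}), $h_w$ changes by at most $1/3$ over distance $\epsilon r$. Thus $h=\min_wh_w$ is at least $2/3$ on $B(x,\epsilon r)$ and at most $1/3$ on $\Sigma$, and $\En(h)\le\sum_w\En(h_w)$. Truncate $3h-1$ to $[0,1]$ and set it to zero beyond $\Sigma$.

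(b) Let $d=d(u,v)\ge1$ and $K\ge1/\epsilon$. Take $f$ from (a), with center $u$ and radius $Kd$. For any $g:\Lambda\to[0,1]$ with $g(u)=1$ and $g(v)=0$,
\[
(C_0d^\zeta)^{-1}\le\En(fg)\le2\En_\Lambda(g)+2C(Kd)^{-\zeta}.
\]
Choose $K$ so that the last term is at most half of the left side.

(c) Given $u\in B$, let $u=u_0,\dots,u_r$ follow a geodesic to $x$ and then stay there. Then $B(u_i,i)\subset B$. By (b), or by using one bond, $R_B(u_i,u_{i'})\le C(i'-i)^\zeta$ for $0\le i'-i\le\max(1,i/K)$. Summing over geometrically growing steps gives $R_B(u,u_i)\le Ci^\zeta$. In particular $R_B(u,x)\le Cr^\zeta$.

For $1\le i\le r$, take an $(i/K)$-net of $B$ with at most $C(r/i)^D$ points. By (b), the net point $v$ nearest to $u_i$ has $R_B(u_i,v)\le Ci^\zeta$, and so $R_B(u,v)\le Ci^\zeta$. Hence $B$ is covered by $Ct^{-2D/\zeta}$ balls of radius $tr^{\zeta/2}$ in the metric $\sqrt{R_B}$, for every $0<t\le1$. (For the smallest $t$, use $|B|\le Cr^D$.) Dudley's entropy bound shows that the mean of $\max|\eta|$ is at most $Cr^{\zeta/2}$. Gaussian concentration \cite{lt} finishes the proof.
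\end{proof}

\paragraph{Known inequalities.}
Let $P_J$ and $\langle\cdot\rangle_J$ refer to the XY-model with weight $\exp\sum_eJ_e\cos\nabla_e\theta$, where $J_e\ge0$, on a finite graph. Put $g_J(x,y)=\langle\cos(\theta_x-\theta_y)\rangle_J$. Differences of angles are measured on the circle. We use five standard facts.

(I) For integer vectors $k$, the functions $\cos k\cdot\theta$ have nonnegative means and covariances \cite{gin}. Their means therefore increase with each $J_e$, and when a set of sites is contracted to one site. Moreover $g_J(x,z)\ge g_J(x,y)g_J(y,z)$. Indeed, fix $\theta_y=0$. The covariance inequality handles $\cos\theta_x\cos\theta_z$, and $\langle\sin\theta_x\sin\theta_z\rangle_J\ge0$ by Griffiths' inequality for the signs of the sines.

(II) If every $\nabla_e\theta$ in the weight is shifted by an arbitrary phase $\chi_e$, the mean of $\cos(\nabla_e\theta-\chi_e)$ is at most the unshifted mean $\langle\cos\nabla_e\theta\rangle_J$ \cite{mmp}. Let $\rho_J$ be the density of $\theta_u-\theta_v$. Conditioning on $\theta_u-\theta_v=t$ contracts $u$ with $v$ and puts phases on the bonds at $u$. Differentiating the logarithm with respect to $J_e$ therefore shows that
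\begin{equation}\label{ratio}
\rho_J(t)/\rho_J(0)\ \text{ is nonincreasing in each }J_e,\text{ and hence at most }1.
\end{equation}

(III) For real $h$, $\langle\cos k\cdot\theta\rangle_J\le\exp[-k\cdot h+\sum_eJ_e(\cosh\nabla_eh-1)]$ \cite{ms}. Suppose that $J\le\beta$ and $0\le\lambda\le1$, and take $h=\pm\lambda f/\sqrt{\beta\En(f)}$. Then $|\nabla_eh|\le1$, so
\begin{equation}\label{msb}
\langle\cos k\cdot\theta\rangle_J\le e^{\lambda^2-\lambda|k\cdot f|/\sqrt{\beta\En(f)}},
\qquad
\langle\cos j(\theta_x-\theta_y)\rangle_J\le e^{\lambda^2-\lambda|j|\sqrt{R(x,y)/\beta}} .
\end{equation}

(IV) The folded angles $\alpha_z=\arccos|\cos\theta_z|\in[0,\pi/2]$ satisfy the FKG lattice condition \cite{chayes}. Their density is the product of two Ising partition functions, with couplings $J_{uv}\cos\alpha_u\cos\alpha_v$ and $J_{uv}\sin\alpha_u\sin\alpha_v$. The mixed derivatives of its logarithm are nonnegative by Griffiths' inequalities. Consequently, given $\alpha_u$, the folded angles are positively associated, and their law is stochastically increasing in $\alpha_u$ \cite{kr}.

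(V) In the model (\ref{ham}), choose $i\ne j$ and write $\sigma^i_z+\ii\sigma^j_z=a_ze^{\ii\theta_z}$. Given the other components of all spins, $\theta$ has law $P_J$ with $J_{uv}=\beta a_ua_v\le\beta$. Since $\langle a_z^2\rangle=2/n$, symmetry and (I) give
\begin{equation}\label{plane}
G(x,y)=\tfrac n2\big\langle a_xa_y\,g_J(x,y)\big\rangle\le g_\beta(x,y).
\end{equation}

\paragraph{Pinned sets.}
Simon's inequality sums over the individual sites of a boundary. On the carpet their number grows with $\xi$, which would cost a logarithm. The next lemma lets us sum over blocks. For a nonempty set $U$, let $\langle\cdot\rangle_U$ be the XY state with $\theta=0$ on $U$, and put $M_U(y)=\langle\cos\theta_y\rangle_U$.

\begin{lemma}\label{sub}
$M_{U\cup U'}(y)\le M_U(y)+M_{U'}(y)$, and $\langle\cos j\theta_y\rangle_U\le M_U(y)$ for integers $j\ge1$.
\end{lemma}

\begin{proof}
We may assume that $y$ is not pinned. We use the random-walk expansion of Brydges, Fr\"ohlich and Spencer \cite{bfs}. Let $\mu_0$ be the uniform probability on the unit circle. For $k\ge1$ let $\mu_k$ have density $(1-|S|^2)^{k-1}/(\pi(k-1)!)$ on the unit disc. Then $\int|S|^{2l}d\mu_k=l!/(l+k)!$. Checking monomials gives $\int Sf\,d\mu_k=\int\partial_{\bar S}f\,d\mu_{k+1}$ for $f$ entire in $S,\bar S$. With $S=1$ on $U$, define
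\[
[f]_k=\int f\exp\Big(\sum_{uv\in E}J_{uv}\operatorname{Re}S_u\bar S_v\Big)\prod_{z\notin U}d\mu_{k_z}(S_z).
\]
For $f=S_y^{j-1}$ and $z\notin U$ we get $[S_zf]_k=\sum_w\frac12J_{zw}[S_wf]_{k+1_z}$. Iterating,
\[
[S_y^j]_0=\sum_{\omega}J_\omega[S_y^{j-1}]_{k(\omega)}.
\]
Here $\omega$ runs over walks from $y$ stopped on first reaching $U$, $J_\omega$ is the product of $J_e/2$ over the steps, and $k_z(\omega)$ counts the departures from $z$. The remainder after $N$ steps tends to zero, because the number of walks grows exponentially while $\mu_k$ has mass $1/k!$. Since $|[S_y^{j-1}]_k|\le[1]_k$, the second claim follows.

Let $Z_U(a)$ be the pinned partition function with couplings $J_{uv}a_ua_v$. For $j=1$ the expansion reads
\[
M_U(y)=\sum_\omega J_\omega\int\frac{Z_U(a)}{Z_U(1)}\,d\nu_\omega(a).
\]
The positive measure $\nu_\omega$ on $[0,1]^V$ depends only on $\omega$, and it has $a_z=1$ wherever $k_z(\omega)=0$. A walk in the expansion of $M_{U\cup U'}$ that ends in $U$ also occurs in that of $M_U$, and it has $a=1$ on $U\cup U'$. Add a field $h\sum_{z\in U'\setminus U}\cos\theta_z$ to $Z_U$. By (I), the $h$-derivative of $\ln[Z_U(a)/Z_U(1)]$ is nonpositive. Letting $h\to\infty$ gives
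\[
Z_{U\cup U'}(a)/Z_{U\cup U'}(1)\le Z_U(a)/Z_U(1).
\]
So these walks contribute at most $M_U(y)$. In the same way the others contribute at most $M_{U'}(y)$.
\end{proof}

\paragraph{Vortices.}
Let $\Omega$ be the event that every $\nabla_e\theta$ has a representative $\omega_e\in[-\pi/3,\pi/3]$. Let $\Omega_0\subset\Omega$ be the event that there is no vortex, that is, $\omega$ sums to zero around every cycle.

\begin{lemma}\label{vortex}
Take any finite connected graph, with root $o$, free field $\eta$ and constant coupling $J=b>0$. Then
\begin{align}
P_b(\Omega_0^c\mid\Omega)&\le2P\big(\max|\eta|\ge\sqrt b/6\big)+2|E|e^{-b/32},\label{v1}\\
P_b(|\theta_z-\theta_o|>s\mid\Omega_0)&\le2e^{-bs^2/4R(o,z)}.\label{v2}
\end{align}
\end{lemma}

Inequality (\ref{v2}) is the usual convexity estimate of Brascamp--Lieb type \cite{bl}. For (\ref{v1}) we apply to the vortex sectors the Gaussian packing argument known from the dual Sudakov inequality \cite{lt}.

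\begin{proof}
Fix $\theta_o=0$. Let $\mathcal L\subset\mathbb R^E$ be the discrete group of vectors that are orthogonal to all gradients and whose cycle sums lie in $2\pi\mathbb Z$. Each $h\in\mathcal L$ determines angles $\psi^h$ with $\psi^h_o=0$ and $\nabla\psi^h=h$ modulo $2\pi$. On $\Omega$ there is a unique decomposition $\omega=\nabla\varphi+h$ with $h\in\mathcal L$, $\varphi$ real and $\varphi_o=0$. Then $\theta=\varphi+\psi^h$, and $\Omega_0$ is the sector $h=0$.

Write $e^{b\cos t}1_{|t|\le\pi/3}=e^{-bt^2/4}w(t)$. The function $w$ is even and log-concave. By orthogonality, the sector $h$ has weight
\[
Z_h=e^{-b\|h\|^2/4}\,\Phi(h),\qquad
\Phi(h)=\int e^{-b\En(\varphi)/4}\prod_ew(\nabla_e\varphi+h_e)\,d\varphi .
\]
Marginals of log-concave functions are log-concave (Pr\'ekopa's theorem, see \cite{bl}). So $\Phi$ is even and log-concave on $\mathbb R^E$, and therefore $\Phi\le\Phi(0)=Z_0$. It follows that
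\begin{equation}\label{theta}
P_b(\Omega_0\mid\Omega)^{-1}\le\sum_{h\in\mathcal L}e^{-b\|h\|^2/4}.
\end{equation}

On pairs $(u,v)\in\mathbb C^V\times\mathbb R^E$ with $u_o=0$, let $\mu$ be the Gaussian probability with density proportional to $\exp[-\frac b8(\|\nabla u\|^2+\|v\|^2)]$. Put
\[
Q=\{\|u\|_\infty<\tfrac12,\ \|v\|_\infty<\tfrac12\},\qquad p_h=(e^{\ii\psi^h}-1,\,h).
\]
The sets $Q+p_h$ are disjoint. Indeed, suppose that those for $h$ and $h'$ meet. Then $|e^{\ii\psi^h}-e^{\ii\psi^{h'}}|<1$ at every site, so $\psi^h-\psi^{h'}$ has a real representative $f$ with $|f|<\pi/3$. The entries of $\nabla f-(h-h')$ lie in $2\pi\mathbb Z$ and have modulus below $2\pi/3+1$, so they vanish. Thus $h-h'$ is a gradient and is orthogonal to gradients, whence $h=h'$.

Since $Q$ is symmetric and $\|\nabla e^{\ii\psi^h}\|\le\|h\|$, a change of variables and Jensen's inequality give $\mu(Q+p_h)\ge e^{-b\|h\|^2/4}\mu(Q)$. Summing over $h$ shows that the right side of (\ref{theta}) is at most $1/\mu(Q)$. Hence $P_b(\Omega_0^c\mid\Omega)\le\mu(Q^c)$. Under $\mu$, the real and imaginary parts of $\sqrt b\,u/2$ are free fields, and the $\sqrt b\,v_e/2$ are standard normal. A union bound gives (\ref{v1}).

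For (\ref{v2}), choose $g$ such that $\varphi_z=\nabla g\cdot\nabla\varphi$ for all $\varphi$. Then $\En(g)=R(o,z)$. Completing the square,
\[
\langle e^{\lambda\varphi_z}\mid\Omega_0\rangle_b
=e^{\lambda^2R(o,z)/b}\,\Phi(2\lambda\nabla g/b)/\Phi(0)\le e^{\lambda^2R(o,z)/b}.
\]
Chernoff's bound completes the proof.
\end{proof}

We return to $\Gamma$ and fix $\delta=1/(2\sqrt n)$.

\begin{lemma}\label{xy}
Let $0\le J\le\beta$ and $d=d(u,v)\ge1$. Suppose that $J\ge\delta^2\beta$ on all bonds of $B(u,Kd)$, or that $d=1$ and $J_{uv}\ge\delta^2\beta$. Then
\[
P_J(|\theta_u-\theta_v|>s)\le Ce^{-cs^2\beta/d^\zeta}\qquad(s>0).
\]
\end{lemma}

\begin{proof}
Put $b=\delta^2\beta$ and $\kappa^2=\beta/d^\zeta$. We may assume $s\le\pi$ and $\kappa\ge1$. Summing the Fourier series of $\rho_J$ with (\ref{msb}) gives $\rho_J(0)\le C\kappa$.

If $d=1$, remove all other bonds in (\ref{ratio}). This gives $\rho_J(t)\le C\kappa e^{-b(1-\cos t)}$, and we integrate. (This case goes back to \cite{bf}.)

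In general, let $J'$ equal $b$ on the bonds of $B(u,Kd)$ and zero elsewhere. The case $d=1$ shows that $\Omega$ fails on this ball with $P_{J'}$-probability at most $Cd^De^{-c\beta}$. Lemma~\ref{vortex} and Lemma~\ref{geo}(b,c) then give
\[
P_{J'}(|\theta_u-\theta_v|>s)\le Cd^De^{-c\beta}+Ce^{-c\kappa^2}+2e^{-cs^2\kappa^2}\le Ce^{-cs^2\kappa^2},
\]
where we used $d^\zeta\le\beta$. Half of the mass of $\rho_{J'}$ thus lies in $|t|\le C/\kappa$, so its maximum $\rho_{J'}(0)$ is at least $c\kappa$. By (\ref{ratio}), $\rho_J(t)\le\rho_{J'}(t)\rho_J(0)/\rho_{J'}(0)\le C\rho_{J'}(t)$.
\end{proof}

\paragraph{From two components to $n$.}
Lemma~\ref{xy} applies in a coordinate plane only where the lengths $a_z$ are bounded below. We secure this by induction on the scale. Call an event $W$ \emph{increasing} if it is an increasing event of the variables $|\sigma^1_z|$, and put $\tau_z=(|\sigma_z^1|,\dots,|\sigma_z^n|)$. Let $P$ be the Gibbs measure of (\ref{ham}).

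\begin{lemma}\label{osc}
Let $(X,\mathbf P)$ be either $(\sigma,P)$ or $(\tau,P(\cdot\mid W))$, where $W$ is increasing and $P(W)>0$. For all $x$ and all $r,s>0$,
\begin{equation}\label{oscb}
\mathbf P\Big(\max_{z\in B(x,r)}|X_z-X_x|>s\Big)\le Ce^{-cs^2\beta/r^\zeta}.
\end{equation}
Moreover $P(|\sigma^1_x|\ge3/4\mid W)\ge c$.
\end{lemma}

\begin{proof}
For a unit vector $X$ write $X^i+\ii X^j=a^{ij}(X)\exp(\ii\vartheta^{ij}(X))$.

\emph{Step 1: one plane.} Let $d=d(u,v)\ge1$. Let $\mathcal A$ be the event that $a^{ij}\ge\delta$ on $B(u,Kd)$, or just at $u$ and $v$ if $d=1$. We claim that
\begin{equation}\label{one}
\mathbf P\big(\mathcal A,\ |\vartheta^{ij}(X_u)-\vartheta^{ij}(X_v)|>s\big)\le Ce^{-cs^2\beta/d^\zeta}.
\end{equation}
Condition on the other components, which determine $\mathcal A$. For $X=\sigma$ the claim is Lemma~\ref{xy}. For $X=\tau$, exchange $i$ and $j$ if necessary so that $j\ne1$. Then $\vartheta^{ij}(\tau_z)=\alpha_z$, and $W$ is a decreasing, possibly trivial, event of $\alpha$. By (IV),
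\begin{align*}
P_J(\alpha_v>\alpha_u+s,\,W\mid\alpha_u)
&\le P_J(\alpha_v>\alpha_u+s\mid\alpha_u)\,P_J(W\mid\alpha_u)\\
&\le P_J(|\theta_u-\theta_v|>s)\,P_J(W\mid\alpha_u).
\end{align*}
The second line holds because folding does not increase distances and $\theta_v-\theta_u$ is independent of $\theta_u$. Integrate over $\alpha_u$ and add the same bound with $u,v$ exchanged. Now apply Lemma~\ref{xy}, average over the other components and divide by $P(W)$. This proves (\ref{one}).

\emph{Step 2: one pair of sites.} Let $X,Y$ be unit vectors and let $i$ maximize $|X^i|$, so that $|X^i|\ge2\delta$. Then some $j\ne i$ satisfies
\[
a^{ij}(Y)\ge\delta,\qquad|X-Y|\le C|\vartheta^{ij}(X)-\vartheta^{ij}(Y)|.
\]
To see this, assume $X^i>0$, so that $|\vartheta^{ij}(X)|\le\pi/4$ for every $j$. On the cap $Y^i\ge\delta$, the vector $Y$ is a Lipschitz function of these angles, because $Y^j/Y^i=\tan\vartheta^{ij}(Y)$. If $Y^i\le-\delta$, any $j$ works. If $|Y^i|<\delta$, take $j$ with $|Y^j|\ge2\delta$, so that $|\vartheta^{ij}(Y)|\ge\arctan2>\pi/4$. Summing (\ref{one}) over $i,j$ now gives
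\begin{equation}\label{pair}
\mathbf P\Big(|X_u-X_v|>s,\ \max_{z\in B(u,Kd)}|X_z-X_u|\le\delta\Big)\le Ce^{-cs^2\beta/d^\zeta}.
\end{equation}
For $d=1$ the condition on the maximum can be dropped.

\emph{Step 3: all scales.} We may assume $s\le2$ and $r\ge1$. Choose $k$ with $2^{k-1}<r\le2^k$. For $0\le j\le k$, let $N_j$ be a maximal set of sites at mutual distances $\ge2^j$, so that $N_0=V$. Pick $\pi_jz\in N_j$ with $d(z,\pi_jz)<2^j$. Put
\[
\Lambda_j=B\big(x,\,2^{k+1}+7K(2^k-2^j)\big),\qquad s_j=\lambda s\,2^{-(k-j)\zeta/4},
\]
with $\lambda$ fixed below. A link of level $0$ is a bond in $\Lambda_0$. A link of level $j\ge1$ is a pair in $(N_{j-1}\cup N_j)\cap\Lambda_j$ at distance at most $3\cdot2^j$. There are at most $C2^{(k-j)D}$ links of level $j$. Call such a link bad if $X$ changes across it by more than $s_j$.

Suppose that no link of level $\le j$ is bad. Let $d(z,z')\le2^j$, with $B(z,2^j)$ and $B(z',2^j)$ contained in $\Lambda_j$. The chain $\pi_0z,\dots,\pi_jz,\pi_jz',\dots,\pi_0z'$ gives
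\[
|X_z-X_{z'}|\le3\sum_{i\le j}s_i\le C_1s_j,
\]
where $C_1$ depends only on $\zeta$. Set $\lambda=\delta/(12KC_1)$. If $j=k$, the maximum in (\ref{oscb}) is then at most $s$. If $j<k$ and $(u,v)$ is a link of level $j+1$, every $z\in B(u,Kd(u,v))$ is reached from $u$ in at most $6K$ such steps. Hence $|X_z-X_u|\le\delta$.

So the event in (\ref{oscb}) forces a bad link, and a bad link of the lowest level realizes the event in (\ref{pair}). With $y=s^2\beta/r^\zeta$, the probability is at most
\[
\sum_{l\ge0}C2^{lD}\exp(-cy2^{l\zeta/2}).
\]
For $y\ge1$ this is at most $Ce^{-cy}$. For $y<1$, (\ref{oscb}) is trivial.

\emph{Step 4: one site.} By symmetry, $P(W\mid\sigma_x)$ depends only on $|\sigma_x^1|$. Take $\sigma_x=(\cos\alpha,\sin\alpha,0,\dots,0)$ with $0\le\alpha\le\pi/2$. By rotation invariance, the conditional law of the components $3,\dots,n$ of all spins does not depend on $\alpha$. Given those components, the probability of $W$ is nonincreasing in $\alpha$ by (IV). Thus $P(W\mid\sigma_x)$ is nondecreasing in $|\sigma_x^1|$, and $P(|\sigma_x^1|\ge3/4\mid W)\ge P(|\sigma_x^1|\ge3/4)$. The latter depends only on $n$, since $\sigma_x$ is uniform on the sphere.
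\end{proof}

\paragraph{The two-point function.}

\begin{theorem}\label{thm1}
Assume (\ref{ass}), $n\ge2$ and $0<T\le1$. For all sites $x,y$, with $t=d(x,y)/\xi$,
\[
e^{-C(t^\zeta+t)}\le\langle\sigma_x\cdot\sigma_y\rangle\le e^{-c(t^\zeta+t)}.
\]
\end{theorem}

\begin{proof}
\emph{Upper bound.} By (\ref{plane}) it suffices to take $n=2$. Let $\ell=\lceil\xi\rceil$ and $\Psi(z)=M_{B(z,\ell)}(y)$, so that $G(x,y)\le\Psi(x)$. Let $N>1/\epsilon$ be an integer. Suppose that $d(z,y)>N\ell$, and let $\Sigma$ be the sphere of radius $N\ell$ about $z$.

The quantity $\Psi(z)$ is the correlation between $y$ and the contracted ball $B(z,\ell)$. It increases if $\Sigma$ is contracted to another single site. That site separates the ball from $y$, so the correlation factorizes. The outer factor is $M_\Sigma(y)$. The inner factor is at most $\exp(1-cN^{\zeta/2})$, by (\ref{msb}) with the cutoff of radius $N\ell$ from Lemma~\ref{geo}(a). Cover $\Sigma$ by $CN^D$ balls of radius $\ell$ centered on $\Sigma$. Then (I) and Lemma~\ref{sub} give
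\[
\Psi(z)\le CN^De^{-cN^{\zeta/2}}\max_{z'\in\Sigma}\Psi(z').
\]
Fix the constant $N$ so that the prefactor is at most $1/e$. Iteration yields $G(x,y)\le e^{1-d(x,y)/N\ell}$, which proves the bound for $t$ above some constant $t_1$. For $t\le t_1$, use the second inequality in (\ref{msb}) with $j=1$ and with $\lambda$ a small multiple of $t^{\zeta/2}$.

\emph{Lower bound.} Integrating (\ref{oscb}) with $X=\sigma$ gives
\begin{equation}\label{short}
1-G(x,y)=\tfrac12\langle|\sigma_x-\sigma_y|^2\rangle\le Ct^\zeta .
\end{equation}
This settles small $t$, and it remains to show that $G(x,y)\ge e^{-C(1+t)}$.

Let $\epsilon_1$ be a small constant. Choose sites $x=x_0,\dots,x_q=y$ on a geodesic, with steps of length at most $\max(1,\lfloor\epsilon_1\xi\rfloor)$ and with $q\le1+2t/\epsilon_1$. Let $W_i$ be the event that $|\sigma^1|\ge1/2$ on $\bigcup_{j\le i}B(x_j,K\epsilon_1\xi)$, and let $W_{-1}$ be the sure event. Put $W_i'=W_{i-1}\cap\{|\sigma^1_{x_i}|\ge3/4\}$. All these events are increasing. By Lemma~\ref{osc}, $P(W_i'\mid W_{i-1})\ge c$. By (\ref{oscb}) with $X=\tau$ and $s=1/4$, we have $P(W_i\mid W_i')\ge1/2$ if $\epsilon_1$ is small. Hence $P(W_q)\ge c^{q+1}$.

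Now use (V) in the plane $(1,2)$. On $W_q$ we have $a_z\ge1/2$ throughout these balls. If $\epsilon_1\xi\ge1$, Lemma~\ref{xy} gives $g_J(x_i,x_{i+1})\ge1-C\epsilon_1^\zeta\ge1/2$. Otherwise $x_ix_{i+1}$ is a bond with $J\ge1/4$, and $g_J(x_i,x_{i+1})\ge c$ by (I). In both cases (I) gives $g_J(x,y)\ge c^q$ on $W_q$. Since $g_J\ge0$ always, (\ref{plane}) yields $G(x,y)\ge\frac n8c^qP(W_q)\ge e^{-C(1+t)}$.
\end{proof}

\paragraph{The helicity modulus.}
Let $n=2$ and let $\Gamma$ be finite. Take $p\ge2$ sites $x_1,\dots,x_p$ at mutual distances between $L$ and $2L$, where $L\ge1$ is an integer. Close the system by adding the energy
\[
-\sum_{i<j}\cos\big(\theta_{x_i}-\theta_{x_j}-A(\phi_i-\phi_j)\big),\qquad\phi\in\mathbb R^p,\quad\sum_i\phi_i=0 .
\]
The helicity modulus is $\gamma=\partial^2F/\partial A^2$ at $A=0$, where $F$ is the free energy. Constants may now depend on $p$.

\begin{theorem}\label{thm2}
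Assume (\ref{ass}). For $0<T\le1$,
\[
c\,|\phi|^2L^{-\zeta}e^{-CL/\xi}\le\gamma\le C\,|\phi|^2L^{-\zeta}e^{-cL/\xi}.
\]
\end{theorem}

\begin{proof}
Let $k$ run over the vectors in $\mathbb Z^p$ with zero sum. Let $g(k)$ be the mean of $\cos\sum_ik_i\theta_{x_i}$ on $\Gamma$ without the closing bonds. Let $q(k)$ be its mean with the closing bonds alone. Both lie in $[0,1]$. A Fourier expansion of the closing weight shows that the partition function is proportional to $\sum_kq(k)g(k)\cos(Ak\cdot\phi)$. Hence
\begin{equation}\label{gam}
\beta\gamma=\frac{\sum_k(k\cdot\phi)^2q(k)g(k)}{\sum_kq(k)g(k)} .
\end{equation}

Put $\kappa^2=\beta/L^\zeta=(\xi/L)^\zeta$. For $k\ne0$ choose $i$ with $|k_i|$ maximal. Inequality (\ref{msb}), with a cutoff of radius $L$ about $x_i$, gives $g(k)\le e^{1-c|k|/\kappa}$. Contracting the other $x_j$ and using both parts of Lemma~\ref{sub} gives $g(k)\le\sum_{j\ne i}G(x_i,x_j)$. By Theorem~\ref{thm1} and the geometric mean of these two bounds,
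\begin{equation}\label{gup}
g(k)\le Ce^{-cL/\xi}e^{-c|k|/\kappa}\qquad(k\ne0).
\end{equation}
On the other hand, $|\exp(\ii\sum_ik_i\theta_{x_i})-1|\le\sum_i|k_i|\,|\sigma_{x_i}-\sigma_{x_1}|$, so (\ref{short}) gives $1-g(k)\le C|k|^2/\kappa^2$. Likewise $1-q(k)\le C|k|^2/\beta\le C|k|^2/\kappa^2$, by comparison with a single bond.

Suppose that $\kappa$ exceeds a large constant. Then $qg\ge1/4$ for $|k|\le c\kappa$. Together with (\ref{gup}), this shows that the denominator in (\ref{gam}) is $\asymp\kappa^{p-1}$ and the numerator is $\asymp|\phi|^2\kappa^{p+1}$. So $\gamma\asymp|\phi|^2L^{-\zeta}$, as required.

Otherwise $L/\xi\ge c$, and the denominator lies between $1$ and $C$. The numerator is at most $C|\phi|^2e^{-cL/\xi}$ by (\ref{gup}). It is at least $c|\phi|^2e^{-CL/\xi}$, from the terms $k=1_i-1_j$, for which $q\ge c$ and $g=G(x_i,x_j)$. Finally $1/\beta=L^{-\zeta}(L/\xi)^\zeta$, and the last factor is absorbed by changing the constants.
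\end{proof}

The closed boundary condition of \cite{mb} joins the three corners of a gasket of order $m$, so $p=3$ and $L=2^m$. The twist there is a uniform vector potential, which on the open gasket is a gradient and can be removed by a change of variables. As for periodic boundaries, we regard each closing bond as one further lattice step along a side. The change of variables then leaves the twist above, with $|\phi|^2=(L+1)^2/2$ in lattice units. Since $|V|\asymp3^m$, Theorem~\ref{thm2} becomes
\begin{equation}\label{gasket}
c\,(4/5)^m\exp(-C2^mT^{\nu})\le\frac{\gamma}{|V|}\le C\,(4/5)^m\exp(-c2^mT^{\nu}),
\qquad\nu=\frac{\ln2}{\ln(5/3)} .
\end{equation}
The modulus per site thus has a plateau of height $\asymp(4/5)^m$, which ends at $T\asymp(3/5)^m$. These are quantitative forms of the two trends observed in \cite{mb}. For $T>1$ the modulus also decays exponentially in $L$, because $\beta\gamma\le\sum_k(k\cdot\phi)^2g(k)$ and $g$ increases with $\beta$. With open boundaries the same change of variables gives $\gamma=0$ on every finite lattice, so that case carries no information about a transition.

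\paragraph{The susceptibility.}
The response of site $x$ to a uniform field, at zero field, is $\chi_x=(\beta/n)\sum_yG(x,y)$. By Theorem~\ref{thm1}, $G\ge c$ on $B(x,\xi)$ and $G\le e^{-cd/\xi}$ everywhere. Summing with (\ref{ass}) gives, for all $n\ge2$ and $T\le1$,
\begin{equation}\label{chi}
\chi_x\asymp T^{-1}\min\big(T^{-D/\zeta},\,|V|\big).
\end{equation}

\begin{table}[ht]
\centering
\begin{tabular}{lcccc}
\hline
 & $D$ & $\zeta$ & $1/\zeta$ & $1+D/\zeta$\\
\hline
gasket & $\ln3/\ln2$ & $\ln(5/3)/\ln2$ & $1.357$ & $3.151$\\
pyramid & $2$ & $\ln(3/2)/\ln2$ & $1.710$ & $4.419$\\
carpet & $\ln8/\ln3$ & $\approx0.204$ & $\approx4.9$ & $\approx10.3$\\
\hline
\end{tabular}
\caption{\label{tab}The last two columns are the exponents of the correlation length and the susceptibility. For the carpet, $\zeta$ is known to exist and to be positive, and the value shown is the numerical estimate of \cite{bbs}.}
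\end{table}

\section{Summary}\label{summary}

On every graph satisfying (\ref{ass}), the $O(n)$ two-point function obeys (\ref{main}). It has the stretched-exponential form of spin-wave theory up to the length $T^{-1/\zeta}$. Beyond that length it decays exponentially, at a rate of order $T^{1/\zeta}$. The exponents of the correlation length and the susceptibility depend only on $D$ and $\zeta$, and not on $n$ or on the order of ramification. This proves the scaling suggested by the resistor analogy \cite{gasb,gam} and sharpens the one-sided result of \cite{kt} to matching bounds. On the gasket, (\ref{gasket}) proves the vanishing of the helicity modulus inferred in \cite{mb} and gives its dependence on size and temperature. The bounds do not determine amplitudes, and they do not apply to transient fractals such as the Menger sponge.

\end{document}
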